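\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathsf{poly}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\n}{n}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\vol}{vol}

\newtheorem{defi}{Definition}[section]
\newtheorem{cor}[defi]{Corollary}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{thm}[defi]{Theorem}

\begin{document}

\title{Approximate Evaluation of Interlace and Tutte Polynomials without Width Bounds}
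\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the interlace polynomial $q(G;y)$ of Arratia, Bollob\'as, and
Sorkin and its companion $Q(G;x)$ defined by Aigner and van der Holst. Both
are $\mathsf{\#P}$-hard to evaluate, and the efficient exact algorithms need
bounded treewidth or cliquewidth. We give a fully polynomial randomized
approximation scheme on all graphs for $0<y\le2$ and for $0<x\le3$. This
includes the ranges in which the defining sums alternate in sign. The same
algorithm approximates the Tutte polynomial of any matroid at every point with
$x,y\ge0$ and $(x-1)(y-1)\le1$. The algorithm of Anari, Liu, Oveis Gharan, and
Vinzant covers the part of this region with $x,y\ge1$. We write each
polynomial as the volume of an explicit polytope, measured along the Bergman
fan of a matroid, and we approximate such volumes by a random walk on the fan.
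\end{abstract}

\section{Introduction}

Arratia, Bollob\'as, and Sorkin \cite{ABS} obtained the interlace polynomial
from a study of Euler circuits in digraphs of indegree and outdegree two.
Aigner and van der Holst \cite{AH} expressed it through $GF(2)$-nullities of
adjacency matrices. They also defined a second polynomial, which plays the same
role for undirected $4$-regular graphs. Both extend Martin polynomials, and
both are special cases of Courcelle's multivariate interlace polynomial
\cite{Cou}. On a fundamental graph of a binary matroid $N$, the first one is
the diagonal $T(N;y,y)$ of the Tutte polynomial \cite{AH}.

Exact evaluation is $\mathsf{\#P}$-hard at almost all points \cite{BH08}, so
exact algorithms restrict the graph. Courcelle \cite{Cou} handles bounded
cliquewidth. Bl\"aser and Hoffmann \cite{BH11} need $2^{3k^2+O(k)}n$
arithmetic operations for $n$ vertices and treewidth $k$. In this paper we
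admit every graph and allow a small relative error instead.

\subsection{Results and Related Work}

Let $G=(V,E(G))$ be a graph, possibly with self loops. We write $\n(G)$ for the
nullity of its adjacency matrix over $GF(2)$, and $G\nabla Y$ for $G$ with the
self loops in $Y$ toggled. The two interlace polynomials are
\[
q(G;y)=\sum_{X\subseteq V}(y-1)^{\n(G[X])},\qquad
Q(G;x)=\sum_{Y\subseteq X\subseteq V}(x-2)^{\n((G\nabla Y)[X])}.
\]
A fully polynomial randomized approximation scheme (FPRAS) returns a value with
relative error at most $\eps$, with probability at least $3/4$, in time
polynomial in $1/\eps$ and the size of the input.

\begin{thm}\label{thm:interlace}
On the class of all graphs, there is an FPRAS for $q(G;y)$ at every rational
$0<y\le2$, and for $Q(G;x)$ at every rational $0<x\le3$.
\end{thm}

\begin{thm}\label{thm:tutte}
Let $x,y\ge0$ be rational with $(x-1)(y-1)\le1$. There is an FPRAS for the
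Tutte polynomial $T(N;x,y)$ of a matroid $N$ given by an independence oracle.
\end{thm}

Both theorems follow from one algorithm (Theorem~\ref{thm:volume}), which
approximates the volume of a polytope along a matroid. For the free matroid
this is the ordinary volume, as in the work of Dyer, Frieze, and Kannan
\cite{DFK}.

Anari, Liu, Oveis Gharan, and Vinzant \cite{ALOV} proved
Theorem~\ref{thm:tutte} for $x,y\ge1$. For graphs, Jerrum and Sinclair
\cite{JS} treated the branch $(x-1)(y-1)=2$ with $x,y>1$. The rest of the
region of Theorem~\ref{thm:tutte} consists of the unit square and two infinite
strips. We know of no published FPRAS for all graphs in these parts, apart from
the trivial point $(0,0)$.

For $y\ge1$ and $x\ge2$, the sums defining $q$ and $Q$ have nonnegative terms.
This part of Theorem~\ref{thm:interlace} is close to the recent FPRAS for
common bases of two matroids \cite{OAI,CL}. That algorithm covers the points
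$y=1$ and $x=2$, and Chen and Liu \cite{CL} apply it to Euler tours. The main
new content of Theorem~\ref{thm:interlace} lies in the ranges $0<y<1$ and
$0<x<2$. Some restriction on the point is needed. By results of Goldberg and
Jerrum on the Tutte polynomial, approximating $q(G;y)$ is
$\mathsf{\#BIS}$-hard for $y>1+\sqrt2$ \cite{GJ12}, and there is no FPRAS for
$y<-1$ unless $\mathsf{RP}=\mathsf{NP}$ \cite{GJ08}.

Our method builds on the Hodge theory of matroids \cite{AHK,ADH}. Intersection
formulas for Tutte and interlace polynomials were found by Ardila, Denham, and
Huh \cite{ADH}, by Berget, Eur, Spink, and Tseng \cite{BEST}, and by Eur, Fink,
Larson, and Spink \cite{EFLS}, and were used to prove log-concavity. Our
Theorem~\ref{thm:formula} is a formula of this kind that involves a single
polytope. Its proof uses widely separated parameters, as Ardila, Eur, and
Penaguiao \cite{AEP} do for the beta invariant. Leake, Lindberg, and Oveis
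Gharan \cite{LLO} used Hodge theory to sample flags of flats with particular
product weights.

\subsection{Obstacles}

For $0<y<1$, the terms of $q(G;y)$ have both signs, and the sum can be
exponentially smaller than the sum of their absolute values. So sampling the
terms does not help. The same holds for the rank expansion of the Tutte
polynomial when $x<1$ or $y<1$.

One can remove the signs by fixing an order and expanding by activities. But
the weights then depend on the order and lose the log-concavity on which
\cite{ALOV} relies. At $y=0$, for instance, one has to sample bases without
broken circuits, and the natural walk on them can mix slowly \cite{ALO}.

The intersection formulas have no signs and no order. However, they count the
solutions of a generic system of equations, and these are isolated points with
no evident way to move between them. We replace the points by a density that a
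random walk can explore.

\subsection{Outline}

Section~\ref{sec:prelim} puts the three polynomials into a common form and
recalls the Bergman fan. Section~\ref{sec:idea} sketches the approach. We
define the volume along a matroid in Section~\ref{sec:volume} and identify the
polynomials as volumes in Section~\ref{sec:formula}. Section~\ref{sec:poincare}
contains the inequality behind rapid mixing, and Section~\ref{sec:algo}
contains the algorithm. Section~\ref{sec:open} lists open questions.

\section{Preliminaries}\label{sec:prelim}

We write $\one_X$ for the indicator vector of a set $X$ and $\e_j$ for a unit
vector. The Euclidean norm is $|z|$ and the maximum norm is $\|z\|$. A
\emph{body} is a compact convex set $K$ with nonempty interior. Its support
function is $h_K(z)=\max_{a\in K}\langle a,z\rangle$. \emph{Smooth} means three
times continuously differentiable.

\subsection{Classed Matroids}

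\begin{defi}
A \emph{classed matroid} is a matroid $M$ of rank $n$ with a partition of its
ground set $E$ into $n$ classes, weights $c_j$ for $j\in E$, and a value
$Z(M)$, of one of the following types.
\begin{enumerate}
\item $M=N\oplus N^*$ for a matroid $N$. A class consists of the two copies of
an element. The weight is $x$ on $N$ and $y$ on $N^*$, and $Z(M)=T(N;x,y)$.
\item Let $|V|=n$ and $d\in\{2,3\}$. For $a\in V$, let $U_a$ be a copy of
$GF(2)^2$ with its nonzero alternating form. Let $L$ be a subspace of
$U=\bigoplus_aU_a$ with $L=L^\perp$. The class of $a$ consists of $d$ distinct
nonzero vectors of $U_a$, and $M$ is represented by their images in $U/L$. All
weights equal one number $c$, and
\[
Z(M)=\sum_S(c-d+1)^{\,n-\rk(S)},
\]
where $S$ ranges over the transversals of the classes.
\end{enumerate}
\end{defi}

The second type comes from Bouchet's isotropic systems \cite{Bou}; see also
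Traldi \cite{Tra}. A graph $G$ with adjacency matrix $A$ gives
$L=\{(A\xi,\xi)\}$. Under the quotient map $(\eta,\xi)\mapsto\eta+A\xi$, the
nonzero vectors of $U_a$ become $\e_a$, $A\e_a$, and $A\e_a+\e_a$. Let $S$
choose the first vector outside $X$, the second on $X\setminus Y$, and the
third on $Y$. Then $n-\rk(S)=\n((G\nabla Y)[X])$. So $Z(M)=Q(G;c)$ for $d=3$.
If we omit the third vectors, we get $Z(M)=q(G;c)$ for $d=2$.

In both types, the weights are constant on each connected component of $M$.

\begin{lem}\label{lem:classed}
Let $\omega$ be a class of a classed matroid $M$.
\begin{enumerate}
\item[(a)] If $S$ avoids $\omega$ and meets every class at most once, then
$|\cl(S)\cap\omega|\le1$.
\item[(b)] One of the following two cases holds.

\emph{Singular case.} The class $\omega$ is a separator of rank one,
$M\setminus\omega$ is classed, and $Z(M)=\gamma Z(M\setminus\omega)$. Here
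$\gamma$ is the weight of a nonloop of $\omega$ if $\omega$ contains a loop,
and $\gamma=|\omega|$ otherwise.

\emph{Regular case.} The elements of $\omega$ are pairwise nonparallel nonloops
spanned by $E\setminus\omega$. For $j\in\omega$, the matroid
$M_j=(M/j)\setminus(\omega\setminus\{j\})$ is classed, and
$Z(M)=\sum_{j\in\omega}Z(M_j)$.
\end{enumerate}
\end{lem}

\begin{proof}
For the first type, (a) says that a circuit and a cocircuit of $N$ do not meet
in exactly one element, and (b) is deletion and contraction.

For the second type, let $\omega\subseteq U_a$. If $j\in\cl(S)\cap\omega$, then
$L$ contains $j$ plus a sum of elements of $S$. Two such vectors with different
$j$ would not be orthogonal. This proves (a).

Since $L=L^\perp$, the projection of $L$ to $U_a$ is the orthogonal complement
of $L\cap U_a$, and $\dim(L\cap U_a)\le1$. If this dimension is one, $L$ splits
as a direct sum and we are in the singular case. The factor is
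$(c-d+1)+(d-1)=c$ if $\omega$ contains a loop, and $d$ otherwise. If the
dimension is zero, then $U_a$ embeds in $U/L$ and is spanned there by the other
summands. The matroid $M_j$ belongs to the subspace obtained from
$\{u\in L\mid u_a\in\{0,j\}\}$ by dropping the component $u_a$. This subspace
is self-orthogonal of dimension $n-1$. The recursion follows by sorting the
transversals by their element in $\omega$.
\end{proof}

\subsection{The Bergman Fan}

Let $M$ be a loopless matroid of rank $r$ on $E$, and let $m=|E|$. A
\emph{flag} $\sigma$ is a maximal chain of flats
$\emptyset=F_0\subset\dots\subset F_r=E$. Its \emph{blocks} are the sets
$B_i=F_i\setminus F_{i-1}$. Put
\[
\iota_\sigma(s)=\sum_{i=1}^r s_i\one_{B_i},\qquad
W=\{s\in\R^r\mid s_1\le\dots\le s_r\}.
\]
The \emph{Bergman fan} $\Sigma$ is the union of the cones $\iota_\sigma(W)$. It
consists of the $z\in\R^E$ whose sublevel sets $\{j\mid z_j\le t\}$ are all
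flats. We call the $s_i$ the \emph{levels} of a point and the $s_{i+1}-s_i$ its
\emph{gaps}.

We write $\int_\Sigma$ for $\sum_\sigma\int_W ds$. For a function $\phi$ on
$\R^E$, we let $D\phi$ and $H\phi$ be the gradient and the Hessian of
$\phi\circ\iota_\sigma$, where $\sigma$ is the flag of the current cone. The
symbols $\nabla\phi$ and $\nabla^2\phi$ refer to derivatives in $\R^E$.

\section{Idea}\label{sec:idea}

If a smooth convex function $\phi$ stays within a constant of $h_K$, then its
gradient sweeps out $K$, and the integral of $\det\nabla^2\phi$ is the volume
of $K$. We integrate $\det H\phi$ over the Bergman fan instead, and call the
result the volume of $K$ along $M$. With a classed matroid we associate the
polytope
\begin{equation}\label{eq:P}
P=\conv\bigl(\{0\}\cup\{c_j\e_j\mid j\in E\}\cup
\{\one_\omega\mid\omega\text{ a class}\}\bigr).
\end{equation}
We will show that $Z(M)$ is $n!$ times the volume of $P$ along $M$.

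For example, let $G$ be a single edge and $d=2$. Then $M$ consists of two
parallel pairs, and $\Sigma$ is a plane. On this plane, $h_P$ is the support
function of the convex hull of $(0,0)$, $(y,0)$, $(1,1)$, and $(0,y)$. For
$0<y\le2$ its area is $y$, and indeed $q(G;y)=2y$. For $y>2$ the point $(1,1)$
falls into the interior and the formula fails. In general, the quadrilateral
$(0,0),(x,0),(1,1),(0,y)$ is convex exactly if $(x-1)(y-1)\le1$. This explains
the region in Theorem~\ref{thm:tutte}.

The volume is the integral of an explicit nonnegative density, so we can try to
sample from it. The fan has exponentially many cones and branches along its
walls. Nevertheless the volume satisfies a Brunn--Minkowski inequality, whose
second variation says that diffusion on the fan mixes rapidly. A diffusion
almost never comes close to three walls at once, and near at most two walls
there are only polynomially many cones. So we can simulate it.

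\section{Volume along a Matroid}\label{sec:volume}

In this section $M$ is any loopless matroid of rank $r$. For a smooth convex
function $\phi$ on $\R^E$, let $\mass(\phi)=\int_\Sigma\det H\phi$. This is the
total mass of a tropical Monge--Amp\`ere measure in the sense of Lagerberg
\cite{Lag}. The basic properties below follow the pattern of pluripotential
theory, and we include their short proofs.

\subsection{Integration by Parts}

\begin{lem}\label{lem:parts}
Let $\phi$ and $v$ be smooth, and let $w$ be continuously differentiable with
compact support. Then
\[
\int_\Sigma w\,\tr\bigl(\adj(H\phi)\,Hv\bigr)
=-\int_\Sigma (Dw)^{\mathsf T}\adj(H\phi)\,Dv .
\]
\end{lem}

\begin{proof}
In each cone, use coordinates $t$ with respect to the basis $b_i=\one_{F_i}$.
The change of coordinates is unimodular and preserves both integrands. The cone
becomes $\{t_1,\dots,t_{r-1}\le0\}$. The rows of the adjugate of a Hessian are
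divergence free. So the difference of the two sides is the integral of the
divergence of $w\adj(H\phi)Dv$, which is a sum of integrals over walls $t_i=0$.

By Cramer's rule, the integrand on such a wall is $w$ times a determinant. Its
$k$th row has the entries $\nabla^2\phi(b_k,b_l)$ in the positions $l\ne i$ and
$\langle\nabla v,b_k\rangle$ in position $i$. This determinant is linear in
$b_i$, and it vanishes if $b_i$ lies in the span of the other $b_k$. The cones
containing the wall correspond to the flats $F$ strictly between $F_{i-1}$ and
$F_{i+1}$. The sets $F\setminus F_{i-1}$ partition $F_{i+1}\setminus F_{i-1}$.
Thus $\sum_F\one_F$ lies in the span of $\one_{F_{i-1}}$ and $\one_{F_{i+1}}$,
and the contributions of these cones cancel.
\end{proof}

\begin{lem}[Comparison]\label{lem:compare}
Let $\phi_1,\phi_2$ be smooth and convex. Assume that, on $\Sigma$, the
difference $\phi_1-\phi_2$ is bounded above and $\phi_2(z)\to\infty$ as
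$|z|\to\infty$. Then $\mass(\phi_1)\le\mass(\phi_2)$.
\end{lem}

\begin{proof}
First let $v$ be smooth and vanish on $\Sigma$ outside a bounded set. The
derivative of $\det H(\phi+tv)$ in $t$ is $\tr(\adj(H(\phi+tv))Hv)$. Its
integral is zero by Lemma~\ref{lem:parts}, applied with $w=1$ on a large ball.
So adding $v$ does not change the mass.

Fix a smooth convex function $\widetilde\max$ of two variables that is
nondecreasing in both and equals the maximum when they differ by at least one.
Given $\eps>0$ and a ball, let $\phi=\widetilde\max(\phi_1+C,(1+\eps)\phi_2)$
with $C$ so large that $\phi=\phi_1+C$ on the ball. On $\Sigma$, we have
$\phi=(1+\eps)\phi_2$ outside a bounded set. Hence the mass of $\phi_1$ in the
ball is at most $\mass(\phi)=(1+\eps)^r\mass(\phi_2)$. Let the ball grow and
let $\eps\to0$.
\end{proof}

\begin{defi}
The \emph{volume of a body $K$ along $M$} is $\vol_M(K)=\mass(\phi)$, where
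$\phi$ is any smooth convex function with $\phi-h_K$ bounded.
\end{defi}

Such a $\phi$ is obtained by mollifying $h_K$. Adding a linear function does
not change the mass, so we may assume that $0$ is interior to $K$. Then
Lemma~\ref{lem:compare} shows that $\vol_M$ is well defined and monotone. It is
also invariant under translations and homogeneous of degree $r$. These
properties make it continuous on bodies. It is finite by the next lemma.

\subsection{Polytopes and the Brunn--Minkowski Inequality}

Let $\A\subseteq\Q^E$ be finite. Consider affine functions
$\ell_a(z)=\langle a,z\rangle+b_a$ for $a\in\A$. We call them \emph{generic} if
the differences $b_a-b_{a_0}$, $a\ne a_0$, are linearly independent over $\Q$.
For a flag $\sigma$ and a set $\B=\{a_0,\dots,a_r\}\subseteq\A$, put
\[
\Delta_{\sigma,\B}=\bigl|\det\bigl(\iota_\sigma^{\mathsf T}(a_1-a_0),\dots,
\iota_\sigma^{\mathsf T}(a_r-a_0)\bigr)\bigr| .
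\]
If $\Delta_{\sigma,\B}\ne0$, the functions of $\B$ agree at exactly one point
$\iota_\sigma(s)$ with $s\in\R^r$. By genericity, $s$ is not on the boundary of
$W$, and no other function has the same value there. If $s\in W$ and the common
value is $\max_a\ell_a$, we call the point a \emph{corner} of
\emph{multiplicity} $\Delta_{\sigma,\B}$. The functions of $\B$ are
\emph{active} at the corner.

\begin{lem}\label{lem:corners}
If $P=\conv\A$ is a body and the $\ell_a$ are generic, then $r!\vol_M(P)$ is
the sum of the multiplicities of all corners.
\end{lem}

\begin{proof}
For every $\beta>0$, the function
$\phi=\beta^{-1}\log\sum_a\exp(\beta\ell_a)$ has mass $\vol_M(P)$. Let
$p_a=\exp(\beta(\ell_a-\phi))$. Then $H\phi$ is $\beta$ times the covariance
matrix of $\iota_\sigma^{\mathsf T}a$ under $p$. The Cauchy--Binet formula
gives
\[
\det H\phi=\beta^r\sum_{|\B|=r+1}\Delta_{\sigma,\B}^2\prod_{a\in\B}p_a .
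\]
Fix $\sigma$ and $\B$ with $\Delta_{\sigma,\B}\neq0$. If $\A$ were equal to
$\B$, then $D\phi$ would map $\R^r$ bijectively onto the interior of a simplex,
and the term of $\B$ would have integral $\Delta_{\sigma,\B}/r!$ over $\R^r$.
For general $\A$, the term is bounded by this one. Substitute
$s=s^*+t/\beta$, where $s^*$ is the point at which the functions of $\B$ agree,
and let $\beta\to\infty$. By dominated convergence, the integral of the term
over $W$ tends to $\Delta_{\sigma,\B}/r!$ if $s^*$ gives a corner, and to zero
otherwise.
\end{proof}

The sum in Lemma~\ref{lem:corners} is the standard expression for the tropical
intersection number $\deg(h_P^r)$ on $\Sigma$ \cite{AR,MS}. These intersection
numbers are multilinear in the functions. The following inequality is the only
deep result that we use.

\begin{thm}[\cite{AHK}, {\cite[Theorem 1.6]{ADH}}]\label{thm:hodge}
Let $P,P'$ be rational polytopes in $\R^E$, and let
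$d_k=\deg(h_P^{r-k}h_{P'}^k)$ on the Bergman fan of a loopless matroid of rank
$r$. Then $d_k\ge d_0^{1-k/r}d_r^{k/r}$ for $0\le k\le r$.
\end{thm}

This is the usual consequence of the Hodge--Riemann relations in degree one.
They hold on the Bergman fan by \cite{AHK}. By \cite{ADH}, they hold on every
simplicial fan with the same support that carries a strictly convex function,
so we may refine the fan until $h_P$ and $h_{P'}$ are linear on its cones. (Up
to sign, our $\Sigma$ is the fan that these papers attach to $M$ with a coloop
added.) Ross \cite{Ross} gives a direct treatment of degree one.

\begin{cor}\label{cor:BM}
For bodies $K,K'$ and $0\le t\le1$, we have
\[
\vol_M((1-t)K+tK')\ge\vol_M(K)^{1-t}\vol_M(K')^t .
\]
\end{cor}

\begin{proof}
For rational polytopes and rational $t$, Theorem~\ref{thm:hodge} gives
\[
\sum_k\binom rk(1-t)^{r-k}t^kd_k\ge\bigl((1-t)d_0^{1/r}+td_r^{1/r}\bigr)^r
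\ge d_0^{1-t}d_r^t .
\]
The general case follows by continuity.
\end{proof}

\section{The Polynomials as Volumes}\label{sec:formula}

\begin{thm}\label{thm:formula}
Let $M$ be a loopless classed matroid of rank $n$ with positive rational
weights. Assume that $\sum_{j\in\omega}1/c_j\ge1$ for the classes $\omega$.
Then the polytope \eqref{eq:P} satisfies $Z(M)=n!\vol_M(P)$.
\end{thm}

The hypothesis means $(x-1)(y-1)\le1$ for the first type and $c\le d$ for the
second. We apply Lemma~\ref{lem:corners} to the functions
\[
\ell_0=0,\qquad \ell_j=c_j(z_j-\alpha_j),\qquad
\ell_\omega=\beta_\omega+\sum_{j\in\omega}z_j ,
\]
where the $\alpha_j$ and $\beta_\omega$ are positive and linearly independent
over $\Q$. The theorem follows from the next two lemmas.

\begin{lem}\label{lem:zero}
The function $\ell_0$ is active at every corner.
\end{lem}

\begin{proof}
Suppose that $z$ is a corner in the cone of $\sigma$ at which the maximum is
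$\lambda>0$. The linear parts of the $n+1$ active functions are affinely
independent on the $n$-dimensional span of the cone. So they satisfy a linear
relation there that is unique up to scaling. Its coefficients $\mu_j$ and
$\mu_\omega$ have a nonzero sum.

Each block lies in a connected component of $M$, so the vector $(1/c_j)_j$ is
in the span of the cone. Write $\sum_{j\in\omega}1/c_j=1+\kappa$, where
$\kappa\ge0$ is the same for all classes. Evaluating the relation at this
vector gives $\sum\mu_j+(1+\kappa)\sum\mu_\omega=0$. Hence
$\sum\mu_\omega\ne0$.

Let $F=\{j\mid c_jz_j<\lambda\}$. In each component of $M$, this is a sublevel
set of $z$. Thus $F$ is a union of blocks, and it is spanned by any set that
contains one element from each of these blocks. If $\ell_j$ is active, then
$j\notin F$. If $\ell_\omega$ is active, then
$\sum_{j\in\omega}z_j<\lambda\le\sum_{j\in\omega}\lambda/c_j$, so $\omega$
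meets $F$. Evaluating the relation at $\one_F$ gives
$\sum\mu_\omega|\omega\cap F|=0$. Therefore some class $\omega^*$ has
$\mu_{\omega^*}\ne0$ and $|\omega^*\cap F|\ge2$.

The linear parts of the other $n$ active functions are linearly independent on
the span of the cone. A nonzero term of their determinant matches each block
with a function that involves an element of the block. The blocks in $F$ can
only be matched with classes. So $F$ is spanned by a set that avoids $\omega^*$
and meets each class at most once. This contradicts
Lemma~\ref{lem:classed}(a).
\end{proof}

The corners are therefore the \emph{vertices} of the system
\begin{equation}\label{eq:system}
z\in\Sigma,\qquad \ell_j(z)\le0\ \ (j\in E),\qquad
\ell_\omega(z)\le0\ \ (\omega\text{ a class}),
\end{equation}
that is, its solutions with $n$ tight inequalities that are linearly
independent on the cone. The multiplicity is the absolute value of their
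determinant. For the induction we allow loops in $M$. We delete their
coordinates and drop all inequalities that involve a loop. Let $N(M)$ be the
sum of the multiplicities of the vertices.

\begin{lem}
The $\alpha_j$ and $\beta_\omega$ can be chosen such that $N(M)=Z(M)$.
\end{lem}

\begin{proof}
Order the classes and choose their parameters from the last class to the first.
The $\alpha_j$ of a class are chosen larger than those of all later classes.
Then $\beta_\omega$ is chosen large enough for the following argument, applied
to each of the finitely many minors obtained by removing the earlier classes as
in Lemma~\ref{lem:classed}(b). It suffices to show that $N$ satisfies the
recursion of that lemma at the first class $\omega$, since $N=Z=1$ for $n=0$.

In the singular case, the system is the product of the system of
$M\setminus\omega$ and a system in one variable, the common level of the
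nonloops of $\omega$. The latter has one vertex. If $\omega$ contains a loop,
some $\ell_j$ is tight there, and the multiplicity is $c_j$. Otherwise
$\ell_\omega$ is tight, and the multiplicity is $|\omega|$.

Now let $\omega$ be regular. Since $E\setminus\omega$ spans $\omega$, no
coordinate in $\omega$ exceeds all coordinates outside $\omega$. So the
inequalities $\ell_j\le0$, $j\in\omega$, hold strictly as a consequence of the
others. Only finitely many points are determined by $n$ equations that do not
involve $\beta_\omega$, and these violate $\ell_\omega\le0$ when $\beta_\omega$
is large. Hence $\ell_\omega$ is tight at every vertex.

Each choice of a flag and of $n-1$ further tight inequalities determines a
point $z^0+\beta_\omega u$, where $z^0$ and $u$ do not depend on
$\beta_\omega$. For large $\beta_\omega$, this point can satisfy
\eqref{eq:system} only if $u\le0$ and $u$ lies in the cone. Then
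$F=\{j\mid u_j<0\}$ is a flat of the flag, and it meets $\omega$. The linear
parts of the other $n-1$ tight inequalities have nonnegative coefficients and
vanish at $u$. So they involve no element of $F$. As they are independent, $F$
is a single block. Thus $F=\cl(\{j\})$ for some $j\in\omega$, and $j$ is the
only element of $\omega$ in $F$.

Independence also shows that every other block contains an element outside
$\omega$. Deleting the coordinates in $F\cup\omega$ therefore gives a vertex of
the system of $M_j$, whose loops are the elements of $F\setminus\{j\}$.
Expanding the determinant along the block $F$ shows that the multiplicity is
unchanged.

Conversely, take a vertex for $M_j$. Its flag extends uniquely to a flag of $M$
with first flat $\cl(\{j\})$, by adding $j$ and taking closures. The equation
$\ell_\omega=0$ determines the level of the first block. For large
$\beta_\omega$, this level is the lowest one, and all other inequalities that
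involve the first block hold strictly. So we have a bijection, and
$N(M)=\sum_{j\in\omega}N(M_j)$.
\end{proof}

\section{A Poincar\'e Inequality on the Fan}\label{sec:poincare}

From now on, $M$ is any loopless matroid of rank $r\ge4$.

\begin{defi}
Let $\Lambda\ge1$. A \emph{$\Lambda$-potential} is a function $\psi$ on $\R^E$
with $\psi(tz)=t^2\psi(z)$ for $t\ge0$ that is smooth away from $0$ and
satisfies
\[
\Lambda^{-1}I\preceq\nabla^2\psi(z)\preceq\Lambda I,\qquad
|\nabla^3\psi(z)|\le\Lambda/|z| .
\]
We put $f=e^{-\psi}\det H\psi$ and $I(\psi)=\int_\Sigma f$. The probability
measure on $\Sigma$ with density $f/I(\psi)$ is denoted by $\mu$.
\end{defi}

The function $h=\sqrt{2\psi}$ is convex and is the support function of a body
$K_\psi$. We write $\hat z=z/h(z)$. The symbol $\poly$ stands for a polynomial
in $m$ and $\Lambda$ that may change from one occurrence to the next.

\begin{lem}\label{lem:polar}
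We have $I(\psi)=\gamma_r\vol_M(K_\psi)$, where
$\gamma_r=2^{r/2}\Gamma(r/2+1)$. Under $\mu$, the radius $h(z)$ is independent
of $\hat z$ and has density proportional to $\rho^{r-1}e^{-\rho^2/2}$.
\end{lem}

\begin{proof}
The function $\det H\psi$ is constant along rays. So the measure
$\det H\psi\,ds$ is a product of a measure for $\hat z$ and the measure
$Cr\rho^{r-1}d\rho$ for $\rho=h(z)$, where $C$ is the measure of $\{h\le1\}$.
This gives the second statement and $I(\psi)=\gamma_rC$.

Take a smooth convex function $\theta$ that is constant near $0$ and has slope
one for large arguments. Then $\theta(h)-h$ is bounded. Use a basis consisting
of $s$ and vectors tangent to the level set of $h$. In it, both
$H\psi=h\,Hh+Dh(Dh)^{\mathsf T}$ and
$H\theta(h)=\theta'Hh+\theta''Dh(Dh)^{\mathsf T}$ are block diagonal. Hence
$\det H\theta(h)=\theta''(\theta'/h)^{r-1}\det H\psi$, and
$\vol_M(K_\psi)=C\int r\,\theta''(\theta')^{r-1}d\rho=C$.
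\end{proof}

For ordinary volume, the passage from a Brunn--Minkowski inequality to a
Poincar\'e inequality is well known; see Colesanti \cite{Col}.
Lemma~\ref{lem:parts} lets us carry it out on the fan.

\begin{thm}\label{thm:poincare}
Every continuously differentiable function $g$ on $\R^E$ with compact support
satisfies $\Var_\mu(g)\le\poly\cdot\E_\mu|\nabla g|^2$.
\end{thm}

\begin{proof}
Write $\|Dv\|_\psi^2=(Dv)^{\mathsf T}(H\psi)^{-1}Dv$. Since
$H\psi\succeq\Lambda^{-1}\iota_\sigma^{\mathsf T}\iota_\sigma$, we have
$\|Dv\|_\psi^2\le\Lambda|\nabla v|^2$.

\emph{Functions of degree two.} Let $v$ be homogeneous of degree two and smooth
away from $0$. For small $|t|$, the function $\psi+tv$ is a potential. The
square root is concave, so
$K_{(1-t)\psi_0+t\psi_1}\supseteq(1-t)K_{\psi_0}+tK_{\psi_1}$. By
Corollary~\ref{cor:BM} and Lemma~\ref{lem:polar}, the function
$J(t)=I(\psi+tv)$ is therefore log-concave.

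We compute its derivatives. Euler's identity gives $D\psi=(H\psi)s$ and
$s^{\mathsf T}Dv=2v$. Lemma~\ref{lem:parts} applies to $w=e^{-\psi}$ and to
$w=ve^{-\psi}$: cutting off near $0$ and near infinity causes errors that tend
to zero, because $H\psi$ is bounded, $|\nabla v|=O(|z|)$, and $e^{-\psi}$
decays rapidly. With the first choice of $w$,
\[
J'(0)=\int_\Sigma\bigl(-vf+e^{-\psi}\tr(\adj(H\psi)Hv)\bigr)
=\int_\Sigma(-v+2v)f=\int_\Sigma vf .
\]
This formula also holds at $t$ near $0$, with the density of $\psi+tv$.
Differentiating it and using the second choice of $w$, we get
\[
J''(0)=\int_\Sigma\bigl(-v^2-\|Dv\|_\psi^2+2v^2\bigr)f .
\]
The inequality $J''J\le(J')^2$ now reads
\begin{equation}\label{eq:two}
\Var_\mu(v)\le\E_\mu\|Dv\|_\psi^2 .
\end{equation}

\emph{Functions of degree zero.} Let $u$ be constant along rays and smooth away
from $0$, with $\E_\mu u=0$. Take $v=\psi u$. As $s^{\mathsf T}Du=0$, we have
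$\|Dv\|_\psi^2=2\psi u^2+\psi^2\|Du\|_\psi^2$. By Lemma~\ref{lem:polar},
$\psi$ is independent of $u$, with $\E\psi=r/2$ and $\E\psi^2=r(r+2)/4$. So
\eqref{eq:two} yields
\begin{equation}\label{eq:zero}
\frac{r(r-2)}4\,\E_\mu u^2\le\E_\mu\psi^2\|Du\|_\psi^2
\le\frac{\Lambda r}4\,\E_\mu\bigl(h^2|\nabla u|^2\bigr).
\end{equation}
In the last step we used that $h^2|\nabla u|^2$ is constant along rays.

\emph{General functions.} By approximation we may assume that $g$ is smooth.
Let $u(z)=\E_\rho\,g(\rho\hat z)$, where $\rho$ has the distribution of the
radius. Then $\Var_\mu(g)=\Var_\mu(u)+\E_\mu\Var(g\mid\hat z)$. The density of
$\rho$ is $1$-strongly log-concave, so it has Poincar\'e constant at most one.
As $|\hat z|^2\le\Lambda$, the second term is at most
$\Lambda\E_\mu|\nabla g|^2$. The derivative of $z\mapsto\hat z$ has norm at
most $(1+\Lambda)/h$. By the Cauchy--Schwarz inequality,
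\[
h^2|\nabla u|^2\le(1+\Lambda)^2\,r\,\E_\rho|\nabla g(\rho\hat z)|^2 .
\]
Applying \eqref{eq:zero} to $u-\E_\mu u$ bounds the first term.
\end{proof}

\section{The Algorithm}\label{sec:algo}

We store a point of $\Sigma$ as its flag and its levels. We first describe the
algorithm with real numbers and discuss precision in Section~\ref{ssec:time}.

\subsection{The Random Walk}

Fix a $\Lambda$-potential and a small $\delta>0$. Let
$k(t)=1-3t^2+2|t|^3$ for $|t|\le1$, and $k(t)=0$ otherwise. Then
$k(t)+k(1-t)=1$ on $[0,1]$. One step of the walk from $z$ has two parts.
\begin{enumerate}
\item Round the coordinates of $z$ independently. The result is
$\bar z\in\delta\mathbb Z^E$ with probability
$\Pr(\bar z\mid z)=\prod_jk((z_j-\bar z_j)/\delta)$.
\item Draw the next point $z'\in\Sigma$ with density proportional to
$f(z')\Pr(\bar z\mid z')$.
\end{enumerate}
This Gibbs sampler is reversible with respect to $\mu$. It is a version of the
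proximal sampler of Lee, Shen, and Tian \cite{LST}, whose convergence under a
Poincar\'e inequality was shown by Chen, Chewi, Salim, and Wibisono
\cite{CCSW}. We use rounding in place of Gaussian noise to keep the steps local.

\begin{lem}\label{lem:gap}
For $\delta\le1$, the walk has spectral gap at least $\delta^2/\poly$, and its
transition operator is positive semidefinite.
\end{lem}

\begin{proof}
Let $\bar g$ be a finitely supported function of $\bar z$, and let
$g(z)=\E(\bar g\mid z)$. On $(0,1)$ we have
\[
\frac{(k')^2}{k(1-k)}=\frac{36}{(1+2t)(3-2t)}\le12 .
\]
By the Cauchy--Schwarz inequality,
$(\partial_jg)^2\le12\delta^{-2}\Var(\bar g\mid z)$ for each $j$.
Theorem~\ref{thm:poincare} gives
$\Var(g)\le\poly\cdot\delta^{-2}\,\E\Var(\bar g\mid z)$. Since
$\Var(\bar g)=\Var(g)+\E\Var(\bar g\mid z)$, it follows that
$\Var(g)\le(1-\delta^2/\poly)\Var(\bar g)$. By density this holds for all
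square-integrable $\bar g$. The transition operator is the product of the map
$\bar g\mapsto g$ with its adjoint.
\end{proof}

Write $f_\sigma(s)$ for the density on the cone of $\sigma$. The definition of
a potential gives
\begin{equation}\label{eq:lip}
|D\log\det H\psi|\le\poly/\|s\|,\qquad
|D\log f_\sigma|\le\poly\cdot(\|s\|+1/\|s\|).
\end{equation}
So there is a polynomial $\Pi$ in $m$ and $\Lambda$ with the following
property. If $\Pi\delta\le\|s\|\le1/(\Pi\delta)$ and $\|s'-s\|\le2\delta$, then
$f_\sigma(s')/f_\sigma(s)\in[1/2,2]$ for every flag $\sigma$. We call a point
\emph{good} if $\Pi\delta\le\|s\|\le1/(\Pi\delta)$ and at most two of its gaps
are at most $4\delta$. All other points are \emph{bad}.

\begin{lem}\label{lem:bad}
The bad points have measure at most $\poly\cdot\delta^3$.
\end{lem}

\begin{proof}
The ratio of $\|s\|$ and $h$ is between $1/\poly$ and $\poly$. Since $r\ge4$,
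Lemma~\ref{lem:polar} shows that $\E h^3$ and $\E h^{-3}$ are at most $\poly$.
Markov's inequality thus handles the condition on $\|s\|$.

Fix three gaps, and let $C_t$ be the set of points where all three are at most
$t\,h(z)$. We claim that $\mu(C_t)\le\poly\cdot t^3$. Let $\nu$ be the measure
$\det H\psi\,ds$, and let $S=C_t\cap\{1/2\le h\le1\}$. As $C_t$ is a union of
rays, $\mu(C_t)\le2\nu(S)/\nu(h\le1)$. By \eqref{eq:lip}, there is
$\tau=1/\poly$ such that increasing each of the three gaps of a point of $S$ by
at most $\tau$ changes $\det H\psi$ by a factor of at most two and keeps
$h\le1+1/r$. We may assume $t\le\tau$. Increasing the gaps by multiples of $t$
gives at least $(\tau/t)^3$ translates of $S$ that overlap only in null sets.
Hence
\[
(\tau/t)^3\nu(S)\le2\nu(h\le1+1/r)\le2e\,\nu(h\le1),
\]
which proves the claim.

By independence of $h$ and $\hat z$, the three gaps are at most $4\delta$ with
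probability at most $\poly\cdot\delta^3\,\E h^{-3}$. We sum over the at most
$r^3$ triples of gaps.
\end{proof}

\begin{lem}\label{lem:step}
A step from a good point can be carried out in expected polynomial time, given
the ability to evaluate $f$.
\end{lem}

\begin{proof}
Let $z=\iota_\sigma(s)$ be good. Every possible next point
$z'=\iota_{\sigma'}(s')$ satisfies $\|z'-z\|<2\delta$. The level $s_i$ is the
least $t$ for which $\{j\mid z_j\le t\}$ has rank at least $i$, so also
$\|s'-s\|<2\delta$. If $s_{i+1}-s_i>4\delta$, then $F_i$ is a sublevel set of
$z'$. Hence $\sigma'$ differs from $\sigma$ in at most two prescribed flats.
There are at most $m^2$ such flags, and we list them using the oracle.

We draw $(\sigma',s')$ with $s'\in W$ from the density proportional to
$f_{\sigma'}(s)\Pr(\bar z\mid\iota_{\sigma'}(s'))$. For a fixed flag, this is a
product of piecewise polynomial functions of the single levels $s_i'$. Its
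iterated integrals over $s_1'\le\dots\le s_r'$ are piecewise polynomial
functions of one variable and can be computed exactly. So we can draw first the
flag and then the levels one after the other. We accept with probability
$f_{\sigma'}(s')/(2f_{\sigma'}(s))\in[1/4,1]$, and otherwise we repeat.
\end{proof}

\begin{cor}\label{cor:sample}
Given $0<\zeta<1/2$ and a random point whose distribution is at most $3\mu$, we
can produce a point within total variation distance $\zeta$ of $\mu$ in time
polynomial in $m$, $\Lambda$, and $1/\zeta$.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:gap}, $T=\poly\cdot\delta^{-2}\log(1/\zeta)$ steps bring the
distance below $\zeta/3$. We give up if the walk reaches a bad point. Its
distribution is at most $3\mu$ at all times, so by Lemma~\ref{lem:bad} this has
probability at most $\poly\cdot\delta\log(1/\zeta)$. A suitable inverse
polynomial $\delta$ makes this smaller than $\zeta/3$. We also give up after
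$O(\log(T/\zeta))$ rejections in one step, which adds at most $\zeta/3$.
\end{proof}

\subsection{Annealing}

\begin{thm}\label{thm:volume}
Let a loopless matroid $M$ of rank $r\ge4$ on $E$ be given by an independence
oracle. Let a finite set $\A\subseteq\Q^E$ and a number $R\ge1$ be given such
that $P=\conv\A$ lies between the balls of radius $1/R$ and $R$ about the
origin. Then $\vol_M(P)$ can be approximated with relative error $\eps$, with
probability at least $3/4$, in time polynomial in $|E|$, $R$, $1/\eps$, and the
bit length of $\A$.
\end{thm}

\begin{proof}
Let $0<\eps<1$ and $\xi=\eps/(100r)$. Choose an integer $p\ge4$ of polynomial
size with $|\A|^{1/p}\le1+\xi$, and put
\[
\psi_P(z)=\frac12\Bigl(\sum_{a\in\A}\max(0,\langle a,z\rangle)^p\Bigr)^{2/p}.
\]
This function is convex, and $h_P\le\sqrt{2\psi_P}\le(1+\xi)h_P$. On the unit
sphere we have $\sqrt{2\psi_P}\ge1/R$, so the chain rule bounds the first three
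derivatives of $\psi_P$ there by a polynomial in $m$, $p$, $R$, and $|\A|$.

Fix a basis $J$ of $M$, and let $z_J$ be the restriction of $z$ to $J$. Put
$\eta=\xi^2/(8m^2)$, $\lambda_0=4R^2/\eta$, and
$\lambda_t=\lambda_0(1+1/r)^{-t}$. Let $L$ be the first index with
$\lambda_L\le\xi/R^2$. For $0\le t\le L$ define
\[
\psi_t(z)=\psi_P(z)+\frac{\lambda_t}2\bigl(|z_J|^2+\eta|z|^2\bigr).
\]
These are $\Lambda$-potentials for a polynomially bounded $\Lambda$, and $L$ is
polynomially bounded as well. Let $f_t$, $I_t$, and $\mu_t$ belong to $\psi_t$.

\emph{The last potential.} We have $h_P\le\sqrt{2\psi_L}\le(1+2\xi)h_P$. By
Lemma~\ref{lem:polar},
\begin{equation}\label{eq:last}
\vol_M(P)\le I_L/\gamma_r\le(1+2\xi)^r\vol_M(P).
\end{equation}

\emph{The first potential.} Each ordering $j_1,\dots,j_r$ of $J$ gives the flag
$F_i=\cl(\{j_1,\dots,j_i\})$. These are exactly the flags for which $J$ meets
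every block. Their cones form a part $\Sigma_J$ of the fan that the map
$z\mapsto z_J$ identifies with $\R^J$, preserving measure. By the choice of
$\lambda_0$,
\[
2\psi_0\le\lambda_0\bigl(|z_J|^2+2\eta|z|^2\bigr).
\]
On $\Sigma_J$ we have $|z|^2\le m|z_J|^2$ and $H\psi_0\succeq\lambda_0I$. Thus
\begin{equation}\label{eq:gauss}
f_0\ge\lambda_0^r\exp\bigl(-\lambda_0(1+\xi)|z_J|^2/2\bigr)
\quad\text{on }\Sigma_J .
\end{equation}

For an upper bound on $I_0$, note that $z_j\le|z_J|$ on all of $\Sigma$,
because $J$ spans. So $|z|\le\sum_j|z_j|\le2m|z_J|-\sum_jz_j$ on $\Sigma$. As
$2m\sqrt{2\eta}=\xi$, it follows that
\[
\sqrt{2\psi_0}\le\sqrt{\lambda_0}\Bigl((1+\xi)\sqrt{1+|z_J|^2}
-\sqrt{2\eta}\sum_jz_j\Bigr)\quad\text{on }\Sigma .
\]
The Hessian of the right hand side is singular on the cones outside $\Sigma_J$.
Hence its mass is the volume of a ball of radius $\sqrt{\lambda_0}(1+\xi)$ in
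$\R^r$. The unit ball has volume $(2\pi)^{r/2}/\gamma_r$. Lemmas
\ref{lem:compare} and \ref{lem:polar}, together with \eqref{eq:gauss}, give
\begin{equation}\label{eq:first}
(1+\xi)^{-r/2}\le\frac{I_0}{(2\pi\lambda_0)^{r/2}}\le(1+\xi)^r .
\end{equation}
Draw $z_J$ from the centered Gaussian distribution with covariance
$(\lambda_0(1+\xi))^{-1}I$ and lift it to $\Sigma_J$. By \eqref{eq:gauss} and
\eqref{eq:first}, the distribution of this point is at most $2\mu_0$.

\emph{The ratios.} We have $\psi_t\ge\psi_{t+1}$ and
$H\psi_t\preceq(1+1/r)H\psi_{t+1}$, so $f_t\le e\,f_{t+1}$. The volume is
monotone, so $I_t\ge I_{t+1}$. Therefore $\mu_t\le3\mu_{t+1}$. Starting from
the Gaussian point, we apply Corollary~\ref{cor:sample} to
$\mu_0,\mu_1,\dots,\mu_L$ in turn. The total variation errors add up, so we can
sample each $\mu_t$ with any inverse polynomial error. Now
\[
\frac{I_t}{I_{t+1}}=\E_{\mu_{t+1}}\frac{f_t}{f_{t+1}}
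\]
is at least one and is the mean of a random variable with values in $[0,e]$.
By Hoeffding's inequality, polynomially many independent runs estimate all $L$
ratios with relative error $\eps/(10L)$, with probability at least $9/10$. We
make the total variation errors of all runs sum to at most $1/10$. The output
is $(2\pi\lambda_0)^{r/2}/\gamma_r$ divided by the product of the estimates. By
\eqref{eq:last} and \eqref{eq:first}, it has relative error at most $\eps$.
\end{proof}

\subsection{Running Time}\label{ssec:time}

The algorithm makes polynomially many steps, and polynomially many bits of
precision suffice for them. The distribution of the next point depends only on
the rounded point $\bar z$, which is stored exactly. The previous point serves
only to list the flags and to guide the rejection. The values $f_\sigma(s)$ can
be computed with relative error $2^{-b}$ in time polynomial in $b$. The levels
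can be drawn to $b$ bits by bisection. The rounding probabilities and the
ratios $f_t/f_{t+1}$ have polynomial Lipschitz constants on the range of
$\|s\|$ that we use. So a polynomial $b$ changes the distribution of each
rounded point, and each estimate, by an exponentially small amount.

\begin{proof}[Proof of Theorems \ref{thm:interlace} and \ref{thm:tutte}]
We have $T(N;0,0)=0$ unless $N$ is empty, so we may exclude this point. Form
the classed matroid $M$ of Section~\ref{sec:prelim}. For a graph, its oracle is
Gaussian elimination. A class that contains a loop is singular. We remove all
such classes and record their factors from Lemma~\ref{lem:classed}(b). If fewer
than four classes remain, we compute $Z(M)$ directly.

Otherwise, $Z(M)=n!\vol_M(P)$ for the polytope \eqref{eq:P}. If the weights are
positive, this is Theorem~\ref{thm:formula}. If exactly one of $x$ and $y$ is
zero in Theorem~\ref{thm:tutte}, then $P$ is still a body, and the identity
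follows by continuity of both sides.

If the weights are positive, $P$ contains the simplex spanned by $0$ and the
$c_j\e_j$. If one weight is zero, it contains the simplex spanned by $0$, the
nonzero $c_j\e_j$, and the $\one_\omega$. For a fixed evaluation point, either
simplex is the image of the standard simplex under a linear map of bounded norm
with bounded inverse. We move its centroid to the origin. Then
Theorem~\ref{thm:volume} applies with $R$ polynomial in $n$.
\end{proof}

\section{Further Questions}\label{sec:open}

Our formula needs weights that are constant on the components of the matroid.
So it does not cover the multivariate interlace polynomial of \cite{Cou,BH11}
with arbitrary vertex weights. Is there an FPRAS for that polynomial when the
ratio of its nullity and rank variables is at most one and no step of its
recursion produces a negative factor?

The polytope stops representing $q(G;y)$ at $y=2$, whereas the hardness result
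quoted in the introduction starts at $y=1+\sqrt2$. We have not determined the
complexity in between, nor for all negative $y$.

Finally, our running time is a polynomial of high degree, and it is polynomial
in $R$ rather than in $\log R$. For ordinary volume, one removes this
dependence by an affine change of coordinates, but such a map does not preserve
the Bergman fan. Can volumes along a matroid be approximated without any
assumption of roundness?

\end{document}
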